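\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Nest}{\textsc{Nest}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{A superlogarithmic lower bound for\\ distributed greedy algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that greedy algorithms cannot, in general, be simulated in a logarithmic
number of rounds in the LOCAL model. There is a locally checkable problem that is
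solved by visiting the vertices in any order and looking only at their
neighbors, but that requires
$\Omega(\log^{3/2}n/(\log\log n)^{5/2})$ rounds on $n$-vertex networks. This
holds even with shared randomness, quantum communication and advance knowledge
of the network. For sequential algorithms of locality $t\le\sqrt n$ the bound is
multiplied by $t$, and for $t\geq\log_2 n$ it holds on graphs of maximum degree
three. For classical randomized algorithms we obtain the same bound for
independent domination when each processor hosts a very large clique of the
input graph. The best previous lower bound for greedy problems that we know of
is the $\Omega(\log n/\log\log n)$ bound of Khoury and Schild, while simulation
by network decomposition takes $O(\log^2n)$ rounds. The proof is a volume
argument in Euclidean space of high dimension.

\medskip\noindent\emph{Keywords:} Distributed LOCAL algorithms, Greedy
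algorithms, SLOCAL model, Independent dominating set, Lower bounds.
\end{abstract}

\section{Introduction}

A set $D$ of vertices dominates a graph if each vertex outside $D$ is adjacent
to a vertex of $D$. The simplest ways to find such a set are greedy. Repeatedly
taking a vertex that dominates the most new vertices gives an $O(\log n)$
approximation of a minimum dominating set~\cite{Johnson,Lovasz}. Repeatedly
taking any vertex that is not yet dominated gives an \emph{independent
dominating set}, which is the same as a maximal independent set (MIS).

We study what it costs to run such algorithms in the LOCAL model of distributed
computing. Here the vertices of a network are processors, which exchange
messages of arbitrary size with their neighbors in synchronous rounds. In the
end every processor must output its own part of the solution, and the cost of an
algorithm is its number of rounds.

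On sparse networks, domination is by now well understood. Lenzen et
al.~\cite{LPW} gave a constant factor approximation in a constant number of
rounds on planar graphs. Heydt et al.~\cite{Heydt} extended this to all classes
of bounded expansion and lowered the planar factor to $11+\varepsilon$. One
version of their algorithm ends with a distributed simulation of the greedy
algorithm, which is fast because the residual degrees are bounded at that point.
The planar factor was then reduced to $8+\varepsilon$~\cite{Waw}, to
$7+\varepsilon$~\cite{AS}, and finally to the optimal value~$7$~\cite{ASW}.

On general networks a constant number of rounds is not enough~\cite{KMW}, and
there is one general method for turning greedy algorithms into distributed ones.
Ghaffari, Kuhn and Maus~\cite{GKM} formalized it by the SLOCAL model. An SLOCAL
algorithm of \emph{locality} $t$ visits the vertices in an arbitrary order and
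decides about each vertex by inspecting the ball of radius $t$ around it. With
the network decompositions of Linial and Saks~\cite{LS}, every such algorithm
can be simulated in $O(t\log^2n)$ randomized rounds. Rozho\v{n} and
Ghaffari~\cite{RG} made the simulation deterministic with polylogarithmic
overhead, and Ghaffari and Grunau~\cite{GG} brought the deterministic overhead
down to $\log^2n$, up to factors polynomial in $\log\log n$. In particular, this
method gives a $(1+\varepsilon)$-approximation of a minimum dominating set in
$\mathrm{poly}(\log n/\varepsilon)$ rounds~\cite{GKM,RG}.

For individual problems one can often do better. An MIS can be found in
$O(\log n)$ randomized rounds~\cite{Luby,ABI}, and Chang and Li~\cite{CL}
approximate covering and packing problems in a nearly logarithmic number of
rounds. The known lower bounds for greedy problems do not pass the logarithm.
For MIS, Kuhn et al.~\cite{KMW} proved $\Omega(\sqrt{\log n/\log\log n})$, and
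Balliu et al.~\cite{BBHORS} proved $\Omega(\log n/\log\log n)$ for deterministic
algorithms. Khoury and Schild improved the randomized bound first to
$\Omega(\sqrt{\log n})$~\cite{KS25} and very recently to
$\Omega(\log n/\log\log n)$~\cite{KS26}.

This leaves open whether \emph{every} greedy algorithm can be simulated in
$O(\log n)$ rounds. The factor $\log^2n$ is the product of the number of colors
and the diameter of the clusters in a network decomposition. Linial and
Saks~\cite{LS} proved lower bounds on these two parameters, but such bounds do
not limit the simulation. An algorithm need not use a decomposition, and even if
it does, a chain of dependent decisions need not travel the full diameter of a
cluster in every color. We show that an overhead of $O(\log n)$ is nevertheless
impossible.

\section{Our contribution}

We prove a lower bound for the simulation of sequential algorithms, transfer it
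to independent domination, and identify the graph parameter behind both results.

The first result uses the following problem, which we call $\Nest_t$. Every
vertex $v$ of an $n$-vertex network receives a \emph{token}
$a(v)\in\{1,\ldots,n^4\}$. It must output a set $L(v)$ of at most $n$ tokens
with $a(v)\in L(v)$, such that
\[
 L(u)\subseteq L(v)\quad\text{or}\quad L(v)\subseteq L(u)
 \qquad\text{whenever }\dist(u,v)\le t.
\]
A solution can be checked in $t$ rounds. It can be found by a deterministic
SLOCAL algorithm of locality $t$: each vertex adds its own token to the union of
the sets that were already output within distance $t$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large $n$ and all
integers $1\le t\le\sqrt n$ there is a connected $n$-vertex network with the
following property. Every LOCAL algorithm that solves $\Nest_t$ on this network
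with probability greater than $1/n$ on every input needs at least
\[
 c\cdot t\cdot\frac{\log^{3/2}n}{(\log\log n)^{5/2}}
\]
rounds. If $t\geq\log_2n$, then the network has maximum degree three.
\end{theorem}

The algorithm may know the network in advance and may use shared randomness or
quantum communication with shared entanglement. Graphs of maximum degree three
form a class of bounded expansion, so the overhead is already present on the
classes considered in~\cite{Heydt}.

Our second result shows that the bound is not an artifact of a problem that
explicitly asks to pass on information. A \emph{hosted graph} over a network $G$
is a graph $G^*$ whose vertices are partitioned into cliques $K_v$,
$v\in V(G)$, such that edges between $K_u$ and $K_v$ occur only if $uv\in E(G)$.
The input of processor $v$ consists of $K_v$ and the edges incident with it. The
usual greedy algorithm finds an independent dominating set of $G^*$ with
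locality one. This task includes the ordinary MIS problem, list coloring with
more colors than neighbors, and the greedily solvable instances of conflict
coloring~\cite{FHK}.

\begin{theorem}\label{thm:dom}
For all sufficiently large $n$ there is a connected $n$-vertex network on which
every randomized LOCAL algorithm that finds an independent dominating set of
every hosted graph with probability at least $1/2$ needs
$\Omega(\log^{3/2}n/(\log\log n)^{5/2})$ rounds. Cliques of size
$2^{2^{O(n^2)}}$ suffice.
\end{theorem}

Here $n$ counts processors. The cliques must have superpolynomial size, as
otherwise Luby's algorithm needs only $O(\log n)$ rounds. We have not optimized
their size. Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|l|c|c|c|}
\hline
Task & Previous lower bound & Our lower bound & General algorithm\\
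\hline\hline
Simulating locality one & $\frac{\log n}{\log\log n}$ \cite{KS26} &
 $\frac{\log^{3/2}n}{(\log\log n)^{5/2}}$ & $\log^2n$ \cite{GKM,LS}\\
MIS of a hosted graph & $\frac{\log n}{\log\log n}$ \cite{KS26} &
 $\frac{\log^{3/2}n}{(\log\log n)^{5/2}}$ & $\log^2n$ \cite{GKM,LS}\\
Ordinary MIS & $\frac{\log n}{\log\log n}$ \cite{KS26} & no new bound &
 $\log n$ \cite{ABI,Luby}\\
\hline
\end{tabular}
\caption{Randomized round complexity, up to constant factors.}\label{tab}
\end{table}

Both theorems follow from one statement about graphs.

\begin{definition}
A \emph{nested family} on a connected graph $G$ assigns to every vertex $v$ a
set $J(v)\subseteq V(G)$ with $v\in J(v)$, such that $J(u)\subseteq J(v)$ or
$J(v)\subseteq J(u)$ for every edge $uv$. Its \emph{radius} is the largest
distance between a vertex $v$ and a vertex of $J(v)$. The \emph{nesting radius}
$\nu(G)$ is the smallest radius of a nested family on $G$.
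\end{definition}

One may think of $J(v)$ as the set of vertices on which the greedy decision at
$v$ depends. On a network $G$ that is known in advance, the worst-case cost of
simulating locality one is $\nu(G)$ up to an additive constant
(Corollary~\ref{cor:upper} and Lemma~\ref{lem:dom}). Let $G_d$ be the graph whose
vertices are the points of $\frac1d\Z^d$ in the cube $[-d^2,d^2]^d$, two points
being adjacent if their Euclidean distance is at most one. It has
$2^{\Theta(d\log d)}$ vertices.

\begin{theorem}\label{thm:geo}
For every integer $d\geq5$ we have
\[
 \frac{d^{3/2}}{21600\,\ln d}\le\nu(G_d)\le30\,d^{3/2}.
\]
\end{theorem}

Let us outline the proof of the lower bound, which has three steps. Fix a nested
family of radius $R$ on $G_d$.

In the first step we replace every set $J(y)$ by the center of its smallest
enclosing ball. The vertices near any point $x$ of the cube form a clique, so
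their sets form a chain. Along a chain the center can move only if the squared
radius grows. As a consequence, for every $k$, the centers of the vertices near
$x$ split into $k$ groups of diameter $O(R/\sqrt k)$.

In the second step we average these centers and obtain a differentiable map $F$
from the cube to $\R^d$. A naive average has weights whose gradients grow
polynomially with $d$, which would destroy the bound. We therefore first sort
the vertices into polynomially many classes according to their radius, and then
average over the classes. This loses only a factor $\log d$.

In the third step we compare volumes. Replacing each of the $k$ groups by a
single point approximates the derivative of $F$ by a matrix of rank less than
$k$. It follows that its $\ell$th singular value is $O(R\log d/\ell^{3/2})$. If
$R$ is much smaller than $d^{3/2}/\log d$, then $F$ shrinks volume everywhere.
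But $F$ moves no point by more than $R+1/2$, so its image contains a large cube,
a contradiction.

Several ingredients are known. Following a center of a nested sequence of sets
is the idea behind nested convex body chasing, see for example~\cite{BKLLS}.
Averaging with weights whose logarithm varies slowly is standard in Lipschitz
extension~\cite{LN} and in low-diameter decompositions~\cite{MPX}. Topological
arguments were used for decompositions already in~\cite{LS}. Finally, Khoury and
Schild~\cite{KS26} use the absence of large homogeneous pairs in random
bipartite graphs to control the entropy of the output of an MIS algorithm. We
use random bipartite graphs for a similar purpose in Section~\ref{sec:dom}. To
our knowledge, the singular value estimate and the resulting bounds are new.

\section{Preliminaries}

All graphs are finite, undirected and simple. We write $\dist(u,v)$ for the
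distance in a graph, $\norm{x}$ for the Euclidean norm, and $[N]$ for
$\{1,\ldots,N\}$.

In our lower bounds the network and the identifiers are fixed and may be known
to all processors. Only the inputs vary. Once the random bits are fixed, the
output of a vertex after $r$ rounds is a function of the inputs within distance
$r$. For Theorem~\ref{thm:main} we need only a weaker property: the
\emph{distribution} of this output depends only on the inputs within distance
$r$. Quantum algorithms have this property as well~\cite{GKMa}.

In the SLOCAL model~\cite{GKM}, the vertices are visited in an order chosen by
an adversary. When $v$ is visited, it reads the ball of radius $t$ around it,
including the states written there so far, and writes its own state and output.
The next lemma relates this model to the nesting radius.

\begin{lemma}\label{lem:order}
The number $\nu(G)$ is the least $r$ for which $V(G)$ has a linear order such
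that the ends of every increasing path are at distance at most $r$.
\end{lemma}

\begin{proof}
Given an order, let $J(v)$ be the set of first vertices of increasing paths that
end in $v$, including the path with one vertex. If $uv$ is an edge and $u<v$,
then $J(u)\subseteq J(v)$, so this is a nested family.

Conversely, given a nested family, order the vertices by $|J(v)|$, breaking ties
arbitrarily. If $uv$ is an edge and $u<v$, then $J(u)\subseteq J(v)$. Hence
every increasing path that ends in $v$ lies in $J(v)$.
\end{proof}

If we run an algorithm of locality one in such an order, then the state of $v$
depends only on the inputs in and next to the increasing paths that end in $v$.
This gives the following.

\begin{corollary}\label{cor:upper}
On a network $G$ that is known in advance, every SLOCAL algorithm of locality
one can be simulated in $\nu(G)+1$ rounds.
\end{corollary}

We use the following standard facts.
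\begin{enumerate}
\item[(F1)] Let $\sigma_1(A)\geq\dots\geq\sigma_d(A)$ be the singular values of
a real $d\times d$ matrix $A$. Their product is $|\det A|$. Their sum
$\norm{A}_*$ is a norm, and $\norm{ab^{\mathsf T}}_*=\norm a\,\norm b$ for
vectors $a,b$. If $B$ has rank at most $k$, then
$\sigma_{k+i}(B+C)\le\sigma_i(C)\le\norm C_*/i$. See~\cite{Bhatia}.
\item[(F2)] Every continuous map from a closed cube to itself has a fixed point
(Brouwer). If a map $F$ to $\R^d$ is continuously differentiable on a
neighborhood of a cube $Q\subseteq\R^d$, then
$\vol F(Q)\le\int_Q|\det DF|$ (the area formula, see~\cite{EG}).
\item[(F3)] A binomial random variable with mean $\mu$ is at least $s$ with
probability at most $2^{-s}$, for every $s\geq6\mu$. See~\cite[Theorem~4.4]{MU}.
\end{enumerate}

\begin{tcolorbox}
For Sections~\ref{sec:centers} to~\ref{sec:volume} we fix
\begin{itemize}
\item an integer $d\geq5$ and the cube $Q=[-d^2,d^2]^d$,
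\item the vertex set $X=Q\cap\frac1d\Z^d$ of $G_d$, with
$|X|=(2d^3+1)^d\le d^{4d}$,
\item a nested family $(J(y))_{y\in X}$ on $G_d$, of radius $R\geq1$.
\end{itemize}
\end{tcolorbox}

Rounding the coordinates shows that every point of $Q$ is within Euclidean
distance $1/(2\sqrt d)\le1/4$ of $X$. For $y,z\in X$ we have
\begin{equation}\label{eq:dist}
 \norm{y-z}\le\dist(y,z)\le2\norm{y-z}+1.
\end{equation}
The first inequality holds since edges have length at most one. For the second,
cut the segment from $y$ to $z$ into pieces of length at most $1/2$ and round
their endpoints to $X$.

\section{Step 1: From nested sets to centers}\label{sec:centers}

Every nonempty finite set in $\R^d$ has a unique smallest enclosing ball. We
keep only the center and the radius of this ball.

\begin{tcolorbox}
For $y\in X$, let $c(y)$ be the center and let $\tau(y)$ be the \emph{squared}
radius of the smallest ball that contains $J(y)$.
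\end{tcolorbox}

\begin{lemma}\label{lem:centers}
For every $y\in X$ we have $0\le\tau(y)\le R^2$ and $\norm{c(y)-y}\le R$. For
all $y,z\in X$ with $\norm{y-z}\le1$ we have
\[
 \norm{c(y)-c(z)}^2\le|\tau(y)-\tau(z)|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dist}, the set $J(y)$ lies in the Euclidean ball of radius $R$
around $y$. Hence $\tau(y)\le R^2$, and $y\in J(y)$ gives $\norm{c(y)-y}\le R$.

For the second statement we may assume that $J(y)\subseteq J(z)$. There is a
point $s\in J(y)$ with $\norm{s-c(y)}^2=\tau(y)$ and
$\langle s-c(y),\,c(z)-c(y)\rangle\le0$. Otherwise, moving $c(y)$ slightly
towards $c(z)$ would give a smaller ball that contains $J(y)$. As $s\in J(z)$,
we obtain
\[
 \tau(z)\geq\norm{s-c(z)}^2\geq\tau(y)+\norm{c(y)-c(z)}^2.\qedhere
\]
\end{proof}

From now on we use the nested family only through Lemma~\ref{lem:centers}.

\section{Step 2: Averaging the centers}\label{sec:smooth}

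\subsection{Slowly varying weights}

Call a function $f\colon\R^d\to[0,\infty)$ \emph{$\Lambda$-regular} if it is
$\Lambda$-Lipschitz and continuously differentiable on the open set where it is
positive. If $p\geq2$, then $f^p$ is continuously differentiable everywhere,
also at the zeros of $f$, and $\norm{\nabla f^p}\le p\Lambda f^{p-1}$.

\begin{lemma}\label{lem:weights}
Let $(f_i)_{i\in I}$ be a nonempty finite family of $\Lambda$-regular functions,
let $p\geq\max\{2,\ln|I|\}$, and let $f=(\sum_if_i^p)^{1/p}$. Then $f$ is
$e\Lambda$-regular and $\sum_if_i^{p-1}\le ef^{p-1}$.

Where $f>0$, the weights $w_i=f_i^p/f^p$ are continuously differentiable, sum to
one, and satisfy
\[
 \sum_{i\in I}\norm{\nabla w_i}\le\frac{2ep\Lambda}{f}.
\]
Both $w_i$ and $\nabla w_i$ vanish wherever $f_i$ does.
\end{lemma}

\begin{proof}
We have $|I|^{1/p}\le e$. The triangle inequality for the $\ell_p$-norm shows
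that $f$ is $|I|^{1/p}\Lambda$-Lipschitz, and $f$ is continuously differentiable
where it is positive because $f^p$ is. H\"older's inequality gives
$\sum_if_i^{p-1}\le|I|^{1/p}f^{p-1}$. Finally,
\[
 \nabla w_i=\frac{\nabla f_i^p-w_i\sum_k\nabla f_k^p}{f^p}.
\]
This vanishes where $f_i=0$, and summing the norms gives
\[
 \sum_i\norm{\nabla w_i}\le\frac{2\sum_i\norm{\nabla f_i^p}}{f^p}
 \le\frac{2p\Lambda\sum_if_i^{p-1}}{f^p}\le\frac{2ep\Lambda}{f}.\qedhere
\]
\end{proof}

\subsection{The averaged map}

We apply Lemma~\ref{lem:weights} twice. The first application is inside a class
of vertices with almost the same value of $\tau$. It needs a large exponent,
which is harmless because nearby vertices of one class have almost the same
center. The second application is across the classes, and there a small exponent
suffices.

\begin{tcolorbox}
Let $m=d^4$, $p=4\ln d$ and $P=dp$, so that $p=\ln m$ and $P\geq\ln|X|$.

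Partition $[0,R^2]$ into consecutive intervals $T_1,\ldots,T_m$ of length
$R^2/m$, and let $X_j=\{y\in X:\tau(y)\in T_j\}$. We ignore empty classes $X_j$.
\end{tcolorbox}

For $y\in X$ let $\varphi_y(x)=\max\{0,1-4\norm{x-y}^2\}$. This function is
$4$-regular. We call $y$ \emph{active at $x$} if $\varphi_y(x)>0$, that is, if
$\norm{x-y}<1/2$. Any two vertices that are active at $x$ are at distance less
than one, so Lemma~\ref{lem:centers} applies to them. Define
\[
 \Phi_j=\Bigl(\sum_{y\in X_j}\varphi_y^P\Bigr)^{1/P},\qquad
 \Phi=\Bigl(\sum_j\Phi_j^p\Bigr)^{1/p},\qquad
 q_y=\frac{\varphi_y^P}{\Phi_j^P}\ \ (y\in X_j),\qquad
 \lambda_j=\frac{\Phi_j^p}{\Phi^p},
\]
where the quotients are defined wherever their denominators are positive. Every
point of $Q$ is within distance $1/4$ of $X$, so on $Q$ we have
$\Phi\geq\max_y\varphi_y\geq3/4$.

\begin{lemma}\label{lem:grad}
At every point of $Q$ we have
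\[
 \sum_j\norm{\nabla\lambda_j}\le80p\qquad\text{and}\qquad
 \sum_{j:\,\Phi_j>0}\lambda_j\sum_{y\in X_j}\norm{\nabla q_y}\le80P.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:weights}, each $\Phi_j$ is $4e$-regular, and
$\sum_{y\in X_j}\norm{\nabla q_y}\le8eP/\Phi_j$ where $\Phi_j>0$. Applying the
lemma to the family $(\Phi_j)_j$ bounds the first sum by $8e^2p/\Phi$. The
second sum is at most $8eP\sum_j\Phi_j^{p-1}/\Phi^p\le8e^2P/\Phi$. Both claims
follow from $\frac43\cdot8e^2<80$.
\end{proof}

\begin{tcolorbox}
Where $\Phi_j(x)>0$, let $c_j(x)=\sum_{y\in X_j}q_y(x)\,c(y)$. Where
$\Phi(x)>0$, let
\[
 F(x)=\sum_{j:\,\Phi_j(x)>0}\lambda_j(x)\,c_j(x).
\]
\end{tcolorbox}

\begin{lemma}\label{lem:F}
The map $F$ is continuously differentiable on a neighborhood of $Q$. At every
$x\in Q$ we have $\norm{F(x)-x}\le R+1/2$ and
\begin{equation}\label{eq:DF}
 DF=\sum_{j:\,\Phi_j>0}c_j\,(\nabla\lambda_j)^{\mathsf T}
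 +\sum_{j:\,\Phi_j>0}\lambda_j\sum_{y\in X_j}(c(y)-c_j)\,(\nabla q_y)^{\mathsf T}.
\end{equation}
\end{lemma}

\begin{proof}
We work on the open set $\{\Phi>1/2\}$, which contains $Q$. Where $\Phi_j>0$,
the product $\lambda_jc_j$ is continuously differentiable. There we have
$\lambda_j=O(\Phi_j^p)$, $\norm{\nabla\lambda_j}=O(\Phi_j^{p-1})$,
$\norm{c_j}=O(1)$ and $\norm{Dc_j}=O(1/\Phi_j)$, with constants that do not
depend on $x$. So the product is $O(\Phi_j^p)$ and its derivative is
$O(\Phi_j^{p-1})$. Since $\Phi_j$ is Lipschitz and $p\geq2$, extending the
product by zero gives a continuously differentiable function whose derivative
vanishes where $\Phi_j=0$.

Now \eqref{eq:DF} is the product rule, together with
$\sum_{y\in X_j}\nabla q_y=0$. Finally, $F(x)$ is a convex combination of
centers $c(y)$ of vertices that are active at $x$, and each of them satisfies
$\norm{c(y)-x}\le R+1/2$.
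\end{proof}

\section{Step 3: The volume argument}\label{sec:volume}

\subsection{Singular values}

The next lemma is the main estimate. It says that the derivative of $F$ is close
to matrices of low rank.

\begin{lemma}\label{lem:rank}
For every $x\in Q$ and every $k\in[d]$ we can write $DF(x)=B+C$, where $B$ has
rank at most $k-1$ and $\norm C_*\le200\,pR/\sqrt k$.
\end{lemma}

\begin{proof}
All functions are evaluated at $x$. Split the indices $1,\ldots,m$ into at most
$k$ groups, each consisting of at most $\lceil m/k\rceil\le2m/k$ consecutive
indices. The values of $\tau$ in the classes of one group differ by at most
$2R^2/k$.

Consider a group $g$ whose classes contain an active vertex. Choose one such
vertex and let $a_g$ be its center. By Lemma~\ref{lem:centers}, the center of
every active vertex in these classes is within distance $R\sqrt{2/k}$ of $a_g$.
For $j\in g$ with $\Phi_j>0$, the point $c_j$ is a convex combination of such
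centers, so
\begin{equation}\label{eq:group}
 \norm{c_j-a_g}\le R\sqrt{2/k}.
\end{equation}
The same argument for a single class shows that every active $y\in X_j$
satisfies
\begin{equation}\label{eq:class}
 \norm{c(y)-c_j}\le R/\sqrt m.
\end{equation}

Let
\[
 B=\sum_ga_g\Bigl(\sum_{j\in g}\nabla\lambda_j\Bigr)^{\mathsf T},
\]
where $g$ ranges over the groups with an active vertex. Recall that
$\nabla\lambda_j=0$ if $\Phi_j=0$, and that the $\lambda_j$ sum to one. Hence
the at most $k$ vectors in parentheses sum to zero, and $B$ has rank at most
$k-1$.

Write $g(j)$ for the group of $j$. By \eqref{eq:DF},
\[
 C=DF-B=\sum_{j:\,\Phi_j>0}(c_j-a_{g(j)})(\nabla\lambda_j)^{\mathsf T}
 +\sum_{j:\,\Phi_j>0}\lambda_j\sum_{y\in X_j}(c(y)-c_j)(\nabla q_y)^{\mathsf T}.
\]
Only active vertices contribute to the last sum, since $\nabla q_y=0$ for the
others. By (F1), \eqref{eq:group}, \eqref{eq:class} and Lemma~\ref{lem:grad},
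\[
 \norm C_*\le80pR\sqrt{2/k}+\frac{80PR}{\sqrt m}
 =80pR\Bigl(\sqrt{2/k}+\frac1d\Bigr)\le\frac{200\,pR}{\sqrt k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:det}
For every $x\in Q$ we have $|\det DF(x)|\le\bigl(2700\,pR/d^{3/2}\bigr)^d$.
\end{lemma}

\begin{proof}
Let $\ell\in[d]$, and apply Lemma~\ref{lem:rank} with $k=\lceil\ell/2\rceil$.
Put $i=\ell-(k-1)$, so that $i\geq\ell/2$. By (F1),
\[
 \sigma_\ell(DF(x))\le\frac{\norm C_*}{i}\le\frac{200\,pR}{(\ell/2)^{3/2}}
 \le\frac{600\,pR}{\ell^{3/2}}.
\]
Multiplying over $\ell$ gives $|\det DF(x)|\le(600\,pR)^d/(d!)^{3/2}$. It
remains to use $d!\geq(d/e)^d$ and $600\,e^{3/2}<2700$.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:geo}]
We may assume that $R\le d^{3/2}$. As $d\geq5$, this implies $R+1/2\le d^2/2$.
Let $Q'=[-d^2/2,d^2/2]^d$ and let $z\in Q'$. By Lemma~\ref{lem:F}, the map
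$x\mapsto z+x-F(x)$ sends $Q$ into $Q$. By (F2) it has a fixed point $x$, and
then $F(x)=z$. Thus $F(Q)\supseteq Q'$. By (F2) and Lemma~\ref{lem:det},
\[
 2^{-d}\vol Q=\vol Q'\le\int_Q|\det DF|
 \le\Bigl(\frac{2700\,pR}{d^{3/2}}\Bigr)^d\vol Q.
\]
We conclude that $R\geq d^{3/2}/(5400\,p)=d^{3/2}/(21600\ln d)$.
\end{proof}

\subsection{Limitations of the method}

The exponent $3/2$ cannot be improved on the graphs $G_d$. The following nested
family comes from the faces of a tiling by cubes.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:geo}]
Let $s=6d+6$. For $x\in X$ let $u_i(x)$ be the distance from $x_i$ to $s\Z$. One
of the $d+1$ intervals $(3j,3j+3]$, $0\le j\le d$, contains none of the numbers
$u_1(x),\ldots,u_d(x)$. Take the least such $j$ and put
$W(x)=\{i:u_i(x)\le3j\}$.

For $i\in W(x)$ let $I_i(x)=[w-s,w+s]$, where $w$ is the multiple of $s$ nearest
to $x_i$. For $i\notin W(x)$ let $I_i(x)$ be the closed interval between
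consecutive multiples of $s$ that contains $x_i$. Define
$J(x)=X\cap\prod_iI_i(x)$, so that $x\in J(x)$.

Let $x$ and $y$ be adjacent, and let $j$ be the index chosen for $x$. Since
$|u_i(x)-u_i(y)|\le1$ for all $i$, we have $W(x)=\{i:u_i(y)\le3j+1\}$. So both
$W(x)$ and $W(y)$ are sublevel sets of $i\mapsto u_i(y)$, and one contains the
other. By symmetry, assume $W(x)\subseteq W(y)$.

If $i\notin W(y)$, then $x_i$ and $y_i$ are both more than $3$ away from $s\Z$,
so $I_i(x)=I_i(y)$. If $i\in W(y)$, then the multiple $w$ nearest to $y_i$
satisfies $|x_i-w|\le3d+1<s/2$, so $I_i(x)$ is $I_i(y)$ or one of its halves.
Hence $J(x)\subseteq J(y)$, and the family is nested.

Every point of $J(x)$ is within Euclidean distance $2s\sqrt d$ of $x$. By
\eqref{eq:dist}, the radius is at most $4s\sqrt d+1\le30\,d^{3/2}$.
\end{proof}

\section{Simulating sequential algorithms}\label{sec:slocal}

We now prove Theorem~\ref{thm:main}. Given a large $n$, let $d$ be the largest
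integer with $(2d^3+1)^d\le n^{1/5}$, and let $X=V(G_d)$. Then
$d=\Theta(\log n/\log\log n)$, and Theorem~\ref{thm:geo} gives
\begin{equation}\label{eq:nu}
 \nu(G_d)=\Omega\Bigl(\frac{\log^{3/2}n}{(\log\log n)^{5/2}}\Bigr).
\end{equation}
We first stretch the edges of $G_d$ to length about $t$.

\begin{lemma}\label{lem:network}
For all sufficiently large $n$ and all $1\le t\le\sqrt n$ there is a connected
$n$-vertex graph $G$ with $X\subseteq V(G)$ such that for all $y,z\in X$
\[
 \tfrac t2\dist_{G_d}(y,z)\le\dist_G(y,z)\le t\dist_{G_d}(y,z).
\]
If $t\geq\log_2n$, then $G$ has maximum degree three.
\end{lemma}

\begin{proof}
If $t<\log_2n$, replace every edge of $G_d$ by a path of length $t$.

Otherwise let $h=\lceil\log_2|X|\rceil$, which is at most $t/4$ for large $n$.
Replace every $y\in X$ by a complete binary tree of depth $h$ with root $y$.
Replace every edge $yz$ by a path of length $t-2h\geq t/2$ between a leaf of the
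tree of $y$ and a leaf of the tree of $z$, using each leaf at most once.

In both cases, vertices that are adjacent in $G_d$ are now at distance at most
$t$. Every path from $y$ to $z$ traverses at least $\dist_{G_d}(y,z)$ of the new
paths completely. The graph has at most $5t|X|^2\le5n^{9/10}<n$ vertices. We
attach a path to one vertex of $X$ to obtain exactly $n$ vertices. In the second
case the roots had degree two, so the maximum degree is three.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be the graph of Lemma~\ref{lem:network}, and consider an algorithm with
$r<\frac t2\nu(G_d)$ rounds. Choose the tokens independently and uniformly from
$[n^4]$. If $\dist_G(v,z)>r$, then the output $L(v)$ is independent of $a(z)$.
Hence
\[
 \Pr\bigl[\,|L(v)|\le n\text{ and }a(z)\in L(v)\,\bigr]\le n^{-3}.
\]
With probability at least $1-1/n$, this event occurs for no such pair $(v,z)$.

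Suppose that it occurs for no pair and that the output is correct. For $y\in X$
let $J(y)=\{z\in X:a(z)\in L(y)\}$. Then $y\in J(y)$. Vertices that are adjacent
in $G_d$ are within distance $t$ in $G$, so the sets $J(y)$ form a nested family
on $G_d$. Every $z\in J(y)$ satisfies $\dist_G(y,z)\le r$, and therefore
$\dist_{G_d}(y,z)\le2r/t<\nu(G_d)$. This contradicts the definition of
$\nu(G_d)$.

So the algorithm succeeds with probability at most $1/n$ on a random input, and
hence on some fixed input. The theorem follows from \eqref{eq:nu}.
\end{proof}

\section{Independent domination}\label{sec:dom}

In this section the output does not name the vertices on which it depends, and
we have to recover a nested family from the behavior of the algorithm. We prove
the following lemma, which holds for every network.

\begin{lemma}\label{lem:dom}
Let $n$ be sufficiently large and let $G$ be a connected $n$-vertex network.
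Every randomized algorithm that finds, with probability at least $1/2$, an
independent dominating set of every graph hosted over $G$ with cliques of size
at most $N=2^{2^{O(n^2)}}$ needs at least $\nu(G)-1$ rounds.
\end{lemma}

\subsection{Random hosted graphs}

\begin{tcolorbox}
For $i\geq0$ let $\theta_i=2^{-4n^2\cdot4^i}$, so that
$\theta_{i+1}=\theta_i^4$. We fix
\[
 \alpha=\theta_{n^2+1},\qquad N=\alpha^{-(n+2)},\qquad \beta=2\log_2N.
\]
For $n\geq3$ we have $\beta=32n^2(n+2)\,2^{2n^2}\le1/\theta_0$.
\end{tcolorbox}

We call the elements of $[N]$ \emph{colors}. Every edge $uv$ of $G$, with an
arbitrary fixed orientation, gets a \emph{table}
$C_{uv}\subseteq[N]\times[N]$ of \emph{compatible} pairs. Every vertex $v$ gets
a \emph{list} $A_v\subseteq[N]$. Each pair belongs to each table, and each color
to each list, independently with probability $\alpha$.

The hosted graph $G^*$ has the cliques $K_v=\{v\}\times A_v$. For every edge
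$uv$, the vertices $(u,a)\in K_u$ and $(v,b)\in K_v$ are adjacent if $a$ and $b$
are not compatible.

\begin{lemma}\label{lem:extend}
With probability $1-o(1)$, every independent dominating set of $G^*$ contains
exactly one vertex of every clique $K_v$.
\end{lemma}

\begin{proof}
Fix $v$ and an arbitrary color for each neighbor of $v$. Each color belongs to
$A_v$ and is compatible with all these colors with probability at least
$\alpha^n$, independently of the other colors. So the probability that no such
color exists, for some $v$ and some choice of colors for its neighbors, is at
most
\[
 nN^n\exp(-\alpha^nN)\le n\exp(n/\theta_0-\alpha^{-2})=o(1).
\]
Otherwise, every independent set that misses a clique $K_v$ leaves a vertex of
$K_v$ undominated. An independent set cannot contain two vertices of a clique.
\end{proof}

Call a table $C$ \emph{sparse} if
$|C\cap(U\times V)|\le6\alpha|U||V|+\beta(|U|+|V|)$ for all $U,V\subseteq[N]$.

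\begin{lemma}\label{lem:sparse}
With probability $1-o(1)$ all tables are sparse. If $C$ is sparse and
$f,g\colon[N]\to[0,\eta]$ both have sum at most $M$, where $\eta>0$, then
\[
 \sum_{(a,b)\in C}f(a)g(b)\le6\alpha M^2+2\beta M\eta.
\]
\end{lemma}

\begin{proof}
By (F3), fixed sets $U,V$ of sizes $i,j\geq1$ violate the inequality with
probability at most $2^{-\beta(i+j)}=N^{-2(i+j)}$. There are at most $N^{i+j}$
such pairs of sets. So a table fails to be sparse with probability at most
$(N-1)^{-2}$, and there are fewer than $n^2$ tables.

For the second statement, put each color $a$ into $U$ with probability
$f(a)/\eta$ and into $V$ with probability $g(a)/\eta$, all independently. Take
expectations in the definition of sparsity and multiply by $\eta^2$.
\end{proof}

\subsection{Predicting the output}

Consider an algorithm with $r$ rounds. We fix its random bits and fix sparse
tables, so that only the lists remain random. If processor $v$ selects exactly
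one vertex $(v,a)$, let $Y_v=a$, and otherwise let $Y_v=1$. The input of a
processor is determined by its own list and the lists of its neighbors. Hence
$Y_v$ is a function of the lists within distance $r+1$ of $v$.

\begin{tcolorbox}
For $S\subseteq V(G)$ and a color $a$, let
$\pi_v^S(a)=\Pr[\,Y_v=a\mid(A_w)_{w\in S}\,]$.

We say that $S$ \emph{predicts $v$ at level $i$} if
$\pi_v^S(Y_v)\geq\theta_i$.
\end{tcolorbox}

Whether $S$ predicts $v$ is an event that depends on the lists. The next lemma
says that a predicting set must contain $v$, and that the two ends of an edge
cannot both need information that the other one lacks.

\begin{lemma}\label{lem:predict}
With probability $1-o(1)$, uniformly over the algorithm, its random bits and the
sparse tables, the following holds for all $0\le i\le n^2$ and all
$S,T\subseteq V(G)$.
\begin{enumerate}
\item If $S$ predicts a vertex $v$ at level $i$ and $Y_v\in A_v$, then $v\in S$.
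\item If $uv\in E(G)$, the colors $Y_u$ and $Y_v$ are compatible, and at level
$i$ the set $S$ predicts $u$ and the set $T$ predicts $v$, then $S\cap T$
predicts $u$ or $v$ at level $i+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$ and write $\theta=\theta_i$. We have $\alpha\le\theta^4$ and
$\beta\theta\le1$.

For the first statement, fix $v$ and $S$ with $v\notin S$. The set
$\{a:\pi_v^S(a)\geq\theta\}$ has at most $1/\theta$ elements and is independent
of $A_v$. So it meets $A_v$ with probability at most $\alpha/\theta\le\theta_0$.

For the second statement, fix $uv$, $S$ and $T$, and condition on the lists of
$S\cap T$. The two sets
\[
 U=\{a:\pi_u^S(a)\geq\theta\}\qquad\text{and}\qquad
 V=\{b:\pi_v^T(b)\geq\theta\}
\]
are now independent, since they depend on the lists of $S\setminus T$ and of
$T\setminus S$, respectively. The conditional expectation of $\pi_u^S(a)$ is
$\pi_u^{S\cap T}(a)$. By Markov's inequality,
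$\Pr[a\in U]\le\pi_u^{S\cap T}(a)/\theta$.

Let $f(a)=\Pr[a\in U]$ if $\pi_u^{S\cap T}(a)<\theta^4$, and let $f(a)=0$
otherwise. Define $g$ in the same way from $v$ and $V$. Both functions are
bounded by $\theta^3$ and have sum at most $1/\theta$. If the statement fails,
then $(Y_u,Y_v)$ is a compatible pair in $U\times V$ with
$\pi_u^{S\cap T}(Y_u)<\theta^4$ and $\pi_v^{S\cap T}(Y_v)<\theta^4$. By
independence and Lemma~\ref{lem:sparse}, such a pair exists with probability at
most
\[
 \sum_{(a,b)\in C_{uv}}f(a)g(b)\le\frac{6\alpha}{\theta^2}+2\beta\theta^2
 \le8\theta_0.
\]

In total we have considered at most $(n^2+1)(n2^n+n^24^n)$ events. Since
$\theta_0=2^{-4n^2}$, the union bound finishes the proof.
\end{proof}

\subsection{Recovering a nested family}

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
Run the algorithm on the random hosted graph. For large $n$, with positive
probability the algorithm succeeds, all tables are sparse, and the conclusions
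of Lemmas~\ref{lem:extend} and~\ref{lem:predict} hold. Fix such an outcome. Then
$Y_v\in A_v$ for all $v$, and $Y_u,Y_v$ are compatible for all edges $uv$.

Start with $i=0$ and let $J(v)$ be the ball of radius $r+1$ around $v$. This set
determines $Y_v$, so it predicts $v$ at level $0$. As long as there is a vertex
$v$ and a proper subset of $J(v)$ that predicts $v$ at level $i+1$, replace
$J(v)$ by this subset and increase $i$ by one. Prediction at one level implies
prediction at all higher levels, so at all times every $J(v)$ predicts $v$ at
level $i$. Each step decreases $\sum_v|J(v)|$, so the process stops with
$i\le n^2$.

By the first part of Lemma~\ref{lem:predict}, we have $v\in J(v)$ for all $v$.
Let $uv$ be an edge. By the second part, $J(u)\cap J(v)$ predicts one of its
ends at level $i+1$, say $u$. As the process has stopped, $J(u)\cap J(v)$ is not
a proper subset of $J(u)$, which means that $J(u)\subseteq J(v)$. We have found
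a nested family of radius at most $r+1$, and hence $r\geq\nu(G)-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Let $G$ be the graph of Lemma~\ref{lem:network} for $t=1$, which is $G_d$ with a
path attached to one vertex. Intersecting the sets of a nested family on $G$
with $V(G_d)$ gives a nested family on $G_d$ whose radius is no larger. So
$\nu(G)\geq\nu(G_d)$, and the theorem follows from Lemma~\ref{lem:dom}
and~\eqref{eq:nu}.
\end{proof}

\section{Conclusion}

We showed that simulating a sequential local algorithm in the LOCAL model can
cost a factor $\log^{3/2-o(1)}n$. Thus the logarithmic running time known for
MIS does not extend to all greedy problems, and it does not even extend to
independent domination once processors may host large cliques. On a network that
is known in advance, the worst-case cost is the nesting radius, up to an
additive constant.

We did not close the gap to the upper bound. The largest nesting radius of an
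$n$-vertex graph lies between $\log^{3/2-o(1)}n$ and $O(\log^2n)$. By
Theorem~\ref{thm:geo}, a larger exponent would need graphs other than $G_d$. For
networks that are not known in advance there may be an additional cost for
finding a good order, which our argument does not use.

Our results also give no new bound for the ordinary MIS problem or for
approximating minimum dominating sets. It would be interesting to know whether a
domination problem of polynomial size, such as finding an inclusion-wise minimal
set cover, needs a superlogarithmic number of randomized rounds, and whether
deterministic algorithms for MIS do.

\end{document}
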